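# Nielsen realisation fails for every nontrivial finite group, even in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every nontrivial finite group $G$ we construct a closed negatively curved Riemannian manifold $M$ and an embedding $G\to\operatorname{Out}(\pi_1M)$ such that no nontrivial subgroup of $G$ is realised by an action by homeomorphisms. This disproves Lück's Nielsen realisation conjecture for hyperbolic fundamental groups. We also construct aspherical examples with centreless fundamental group in every dimension $d\ge4$, with hyperbolic fundamental group already in dimension four. Our examples show that the dimension bound in Kremer's realisation theorem is sharp.

## 1. Introduction

Let $M$ be a closed aspherical manifold with fundamental group $\pi$, and let $G$ be a finite group. Call a homomorphism $\varphi\colon G\to\operatorname{Out}(\pi)$ *realisable* if it is induced by an action of $G$ by homeomorphisms on some closed manifold homotopy equivalent to $M$. The action need not be locally linear or effective. The Nielsen realisation problem asks for such an action on $M$ itself.

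If $\pi$ has nontrivial centre, there is an algebraic obstruction, found by Raymond and Scott [RS]. One therefore assumes that $\pi$ is centreless.

### Previous results

Realisation holds for surfaces [Ke], for orientable Haken 3-manifolds [Zi], and for hyperbolic manifolds by Mostow rigidity. The smooth problem has negatively curved counterexamples [FJ], but these are realisable by homeomorphisms.

Block and Weinberger [BW] gave topological counterexamples for $G=C_2$; see also [CWY]. Their fundamental groups contain $\mathbb Z^2$. They also have a construction for odd primes, but point out that it is insufficient for the Nielsen problem, because fixed sets need not be manifolds [BW, §2.2]. To my knowledge, no counterexample with $\pi$ centreless and $G$ of odd order was known.

Lück conjectured that every finite subgroup of $\operatorname{Out}(\pi)$ is realised on $M$ when $\pi$ is word-hyperbolic [Lü, Conjecture 1.22]. Davis and Lück [DL] record that no counterexample is known in this case. For hyperbolic $\pi$ in high dimensions, realisation has been proved:

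- when the associated extension of $G$ by $\pi$ is torsion-free [Lü, Remark 1.21];
- for odd-order cyclic groups, under hypotheses corresponding to a discrete singular set [DL];
- by Kremer [K1], when $G=C_p$ with $p$ odd, $M$ is oriented of dimension $d\ge6$, and the homotopy fixed set $M^{hC_p}$ is homotopy equivalent to a closed PL manifold of dimension at most $(d-2)/2$.

### New results

**Theorem A.** *Let $G$ be a nontrivial finite group and let $d\ge4$. There are a closed aspherical topological $d$-manifold $M$ with centreless fundamental group $\pi$ and an embedding $\varphi\colon G\to\operatorname{Out}(\pi)$ whose restriction to every nontrivial subgroup is non-realisable.*

*The group $\pi$ can be taken word-hyperbolic if $d=4$, and also if*

$$d\ge 8\text{ is even,}\quad\text{or}\quad G\text{ is a 2-group and }d\ge6.\tag{$*$}$$

**Theorem B.** *Assume $(*)$ and let $\varepsilon>0$. Then $M$ in Theorem A can be taken to be a smooth Riemannian manifold with sectional curvatures in $[-1-\varepsilon,-1]$.*

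Thus Lück's conjecture fails for every nontrivial finite group. The next statement shows that Kremer's bound $(d-2)/2$ cannot be raised by one.

**Corollary C.** *Let $p$ be an odd prime and let $d\ge8$ be divisible by four. There is a non-realisable $C_p\subset\operatorname{Out}(\pi_1M)$, with $M^d$ closed, oriented and aspherical and $\pi_1M$ hyperbolic, such that $M^{hC_p}$ is homotopy equivalent to a closed PL manifold of dimension $d/2$.*

**Corollary D.** *For every prime $p$ and every even $d\ge8$, there is a hyperbolic group with boundary $S^{d-1}$ and with a torsion-free subgroup of index $p$ that has no proper cocompact action on any contractible manifold without boundary.*

Corollary D answers the Manifold Model Question of [DL] negatively for hyperbolic groups. By contrast, a torsion-free hyperbolic group with boundary $S^{d-1}$, $d\ge6$, always has such an action [BLW].

The four-dimensional examples are only constructed as topological manifolds. For groups of odd order, we do not obtain hyperbolic examples in dimension six or in odd dimensions.

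### Method

We construct an exotic $C_p$-action on the boundary of a manifold $V$ homotopy equivalent to a graph. Two different lifts of this action to $\partial\widetilde V$ have linked fixed spheres. Relative hyperbolisation embeds $V$ in a closed aspherical manifold so that the action extends over the complement of $V$. In any realisation, the linking would force two disjoint fixed sets to meet.

The scheme of combining an exotic boundary action with relative hyperbolisation is due to Block and Weinberger. Building on work of Shirokova, they also use self-intersections of a fixed set as an obstruction [BW, §2.2]. There are two new ingredients here. First, intersection numbers between *different* fixed sets obstruct even wild actions (§2). Second, the exotic action can be built over a *free* group, which permits negative curvature (§§3–4).

Homology is integral unless indicated otherwise.

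## 2. An obstruction to arbitrary topological actions

**Lemma 2.1.** *Let $P$ have prime order $p$. Let $f\colon Z\to Y$ be a proper $P$-map from a manifold to a locally finite, finite-dimensional $P$-CW complex, and suppose that $f$ is an ordinary homotopy equivalence. Let $\alpha\in H_k(Z)$ be such that $f_*\alpha$ comes from $H_k(Y^P)$. Then, for every $m\ge1$ and every open $U\supset Z^P$, the reduction of $\alpha$ modulo $p^m$ comes from $H_k(U;\mathbb Z/p^m)$.*

*Proof.* Put $A=\mathbb Z/p^m$. The mapping cylinder $I_f$ is metrisable and finite-dimensional, and the Čech cohomology $\check H^*(I_f,Z;\mathbb F_p)$ vanishes. Smith theory for pairs [Br, III.7] gives $\check H^*(I_f^P,Z^P;\mathbb F_p)=0$. By the coefficient exact sequences, the same holds with coefficients in $A$. Hence

$$f^*\colon H^*(Y^P;A)\xrightarrow{\ \cong\ }\check H^*(Z^P;A).\tag{1}$$

The ring $A$ is self-injective. So $H^k(-;A)=\operatorname{Hom}_A(H_k(-;A),A)$, and homomorphisms to $A$ separate the elements of any $A$-module. If the conclusion failed, there would therefore be $u\in H^k(Z;A)$ with $u|_U=0$ and $\langle u,\alpha\rangle\ne0$.

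Write $u=f^*v$. The class $u$ restricts to zero in $\check H^k(Z^P;A)$, so $v|_{Y^P}=0$ by (1). Then $\langle u,\alpha\rangle=\langle v,f_*\alpha\rangle=0$, a contradiction. ∎

Recall that a model for $\underline E\Gamma$ is a $\Gamma$-CW complex with finite stabilisers in which every finite subgroup has contractible fixed set.

**Proposition 2.2.** *Let $M^d$ be closed and aspherical, with centreless fundamental group $\pi$. Let $M\to B$ be a homotopy equivalence to a finite $G$-CW complex, and let $\varphi\colon G\to\operatorname{Out}(\pi)$ be the resulting homomorphism. Assume the following.*

1. *The universal cover $E$ of $B$ is a model for $\underline E\Gamma$, where $\Gamma$ is the group of all lifts of the $G$-action.*
2. *There is a connected regular cover $\overline B\to B$ to which every element of $G$ lifts, and the corresponding cover $\overline M$ is orientable.*
3. *The action of a subgroup $C\subset G$ of prime order $p$ has two different lifts $P_1,P_2\cong C$ to $\overline B$.*
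4. *There are classes $a_i\in H_{k_i}(\overline B^{P_i})$, with $k_1+k_2=d$, whose images in $H_*(\overline B)\cong H_*(\overline M)$ have nonzero intersection number.*

*Then $\varphi|_C$ is not realisable.*

*Proof.* Suppose that an action on $M'$ realises $\varphi|_C$. Since $\pi$ is centreless, an extension with kernel $\pi$ is determined by its outer action. So the group of lifts of this action to $\widetilde M'$ is the preimage $\Gamma_C$ of $C$ in $\Gamma$.

This action of $\Gamma_C$ is proper and cocompact. An invariant partition of unity maps $\widetilde M'$ equivariantly to the nerve of an invariant locally finite cover by relatively compact open sets. The nerve has finite stabilisers, so it maps equivariantly to $E$. Dividing by $\pi$ gives a homotopy equivalence $M'\to B$ of compact spaces. On the covers we obtain a proper homotopy equivalence $f\colon\overline M'\to\overline B$, equivariant for both $P_1$ and $P_2$.

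Let $\alpha_i\in H_{k_i}(\overline M')$ correspond to $a_i$. Proper homotopy equivalences preserve orientability and, up to sign, intersection numbers. Hence $\alpha_1\cdot\alpha_2\ne0$.

The fixed sets of $P_1$ and $P_2$ in $\overline M'$ are disjoint, since $\langle P_1,P_2\rangle$ contains a nontrivial deck transformation. Choose disjoint open neighbourhoods of them. By Lemma 2.1, the reductions of $\alpha_1$ and $\alpha_2$ modulo $p^m$ are carried by these neighbourhoods. So $p^m$ divides $\alpha_1\cdot\alpha_2$ for every $m$, a contradiction. ∎

## 3. Periodic links

Fix a group $C$ of prime order $p$. Let $\mathbb U^c$ denote $\mathbb R^c$ with $C$ acting by multiplication by $p$-th roots of unity, where $c$ must be even if $p$ is odd. For $c,k\ge2$, let $S(c,k)$ be the unit sphere in $\mathbb U^c\oplus\mathbb R^k$, with trivial action on $\mathbb R^k$. Its fixed set is the *axis* $L=S^{k-1}$, and equivariantly

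$$S(c,k)\setminus L\cong S(\mathbb U^c)\times\mathbb R^k .$$

A *periodic sphere of type $(c,k)$* is a smooth embedding $K\colon S^{c-1}\to S(c,k)\setminus L$ such that:

- its normal bundle is trivial;
- its $p$ translates are pairwise disjoint;
- its projection to $S(\mathbb U^c)$ has nonzero degree $\ell(K)$.

Each translate has linking number $\pm\ell(K)$ with $L$. For example, the graph of a smooth map $S(\mathbb U^c)\to\mathbb R^k$ that is injective on each orbit is a periodic sphere.

Call $K$ *unlinked* if its translates extend to $p$ disjoint smooth embeddings of $D^c$. These discs may meet $L$ and need not be permuted by $C$.

**Lemma 3.1.** *Suppose that $n\ge8$ is even, or that $p=2$ and $n\ge6$. Then $n=c+k$ with $k\ge c\ge3$ such that there are an unlinked periodic sphere of type $(c,k)$ and a periodic sphere of type $(k,c)$. If $4\mid n$, one can take $c=k$.*

*Proof.* For odd $p$, choose even $c,k$ with $k-c\in\{0,2\}$. For $p=2$, choose $k-c\in\{0,1\}$.

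*The case $k=c$.* Fix a unit vector $e\in\mathbb R^c$, and let $A$ be the graph of $x\mapsto x+2e$. Reflection of the second factor in $e^\perp$ gives an orientation-reversing equivariant diffeomorphism $\rho$ of $S(c,c)$. The translates of $A$ and those of $\rho A$ lie in opposite open hemispheres.

Join $A$ to $\rho A$, respecting their orientations, by a thin tube along a generic arc. The resulting sphere $K$ misses the axis, has disjoint translates, and has $\ell(K)=2$. For $g\ne h$,

$$\operatorname{lk}(gK,hK)=\operatorname{lk}(gA,hA)+\operatorname{lk}(\rho gA,\rho hA)=0.$$

For $c\ge3$, smooth links of $(c-1)$-spheres in $S^{2c-1}$ are classified by their pairwise linking numbers [H1, H2]. So $K$ is unlinked, and in particular has trivial normal bundle. It serves as both spheres.

If $k>c$, the graph of the inclusion $S^{c-1}\subset\mathbb R^k$ is a periodic sphere of type $(c,k)$. It is unlinked by general position, since $c+k-1\ge2(c-1)+2$. It remains to find one of type $(k,c)$.

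*The case $k=c+2$, with $p$ odd and $c\ge4$.* It suffices to find an equivariant map from $S(\mathbb U^{c+2})=S^{c+1}$ to the configuration space $\mathrm{Conf}$ of injections $C\to\mathbb R^c$. One coordinate of such a map is injective on orbits, and remains so after a small smoothing.

The space $\mathrm{Conf}$ is $(c-2)$-connected, and its homology lies in degrees divisible by $c-1$. The group $\pi_{c-1}(\mathrm{Conf})$ has a basis, up to sign, indexed by the two-element subsets of $C$. Since $p$ is odd, it is a free $\mathbb ZC$-module. The first obstruction to an equivariant map therefore lies in a sum of copies of $H^c(S^{c+1})=0$. So there is an equivariant map on the $c$-skeleton.

The remaining obstruction lies in $H^{c+1}_C(S^{c+1};\pi_c\mathrm{Conf})$. Since $H_c(\mathrm{Conf})=0$, the coefficient group is a quotient of $\pi_{c-1}(\mathrm{Conf})\otimes\mathbb Z/2$. By transfer, forgetting the action is injective on this cohomology group. The non-equivariant obstruction vanishes: the $(c-1)$-skeleton is null-homotopic in the $c$-skeleton, so our map on the $(c-1)$-skeleton extends over $S^{c+1}$. Hence the required equivariant map exists.

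*The case $k=c+1$, with $p=2$.* The immersion

$$S^c\to\mathbb{RP}^c\times\mathbb R^c,\qquad x\mapsto([x],x_1,\dots,x_c)$$

has trivial normal bundle and exactly one double point. Its double point loop is the generator $g$ of the fundamental group. Tube together two disjoint copies so that the lift to $S^c\times\mathbb R^c$ has degree $\pm2$.

Wall's self-intersection invariant of the result is $\pm g\pm g$ in $\mathbb ZC/\{x-(-1)^c\bar x\}$. Here $\bar g=(-1)^{c+1}g$, so $2g=0$ and the invariant vanishes. Since $c\ge3$, the immersion is regularly homotopic to an embedding [Wa, Theorem 5.2]. A lift of this embedding is the required sphere. ∎

In the classical dimension we use a weaker property than being unlinked.

**Lemma 3.2.** *For every $p$ there is a periodic sphere of type $(2,2)$ whose translates bound pairwise disjoint immersed discs in $D^4$.*

*Proof.* For a periodic sphere $K\subset S^3$, consider the oriented link $J=(gK)_{g\in C}$, with components labelled by $C$. By Milnor [Mi], $J$ is link-homotopically trivial, and so bounds such discs, if $\bar\mu_J(I)=0$ for all non-repeating sequences $I$ of labels.

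Start with any periodic sphere, such as the graph of $S^1\subset\mathbb R^2$. Suppose inductively that the non-repeating invariants of length less than $r$ vanish, where $2\le r\le p$. Those of length $r$ are then integers, with three properties:

- They are unchanged by translating $I$ by an element of $C$, because $C$ acts by orientation-preserving symmetries.
- They change sign on replacing $J$ by its reversed mirror image $-J$.
- They add under connected sums along bands that each meet a separating sphere in one arc [Kr].

View the action as a rotation of $\mathbb R^3$. Place $p$ copies $J_1,\dots,J_p$ of $J$ in invariant balls along the axis. Place a copy of $-J$ in a small ball away from the axis and take its $p$ translates, translating the labels too. Choose the $2p$ balls to be disjoint.

Join each component of each link other than $J_1$ to the equally labelled component of $J_1$ by an orientation-compatible band. Each band should avoid the axis, leave its initial ball once, and meet no other ball except that of $J_1$. The components are permuted freely, so general position lets us choose the bands disjointly and equivariantly.

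The new link is the orbit of a periodic sphere of degree $p\,\ell(K)\ne0$. Its non-repeating invariants of length less than $r$ vanish, and those of length $r$ equal $p\,\bar\mu_J(I)-p\,\bar\mu_J(I)=0$. The step $r=p$ completes the proof. ∎

## 4. The building block

Let $n$ be as in Lemma 3.1, and let $K_1,K_2$ be the spheres of types $(c,k)$ and $(k,c)$ given there. Frame $K_1$ using a spanning disc, and frame $K_2$ arbitrarily. We also allow $n=4$. In that case put $c=k=2$, take both spheres from Lemma 3.2, and use the zero framings. In all cases, frame the translates equivariantly.

Let $\mathbb D_1,\mathbb D_2$ be the $n$-balls bounded by $S(c,k)$ and $S(k,c)$. Attach $p$ handles $D^c\times D^k$ to $\mathbb D_1$ along the translates of $K_1$, and call the result $U$. Glue the $p$ regions $D^c\times S^{k-1}\subset\partial U$ equivariantly to the framed tubular neighbourhoods of the translates of $K_2$ in $\partial\mathbb D_2$. After smoothing corners we obtain a compact smooth $C$-manifold

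$$W=U\cup\mathbb D_2,\qquad N:=\partial W=Y_1\cup Y_2 .$$

Here $Y_i\subset\partial\mathbb D_i$ is the exterior of the translates of $K_i$. The two exteriors are glued along $p$ copies of $S^{c-1}\times S^{k-1}$. The fixed set of $W$ consists of two discs $F_i=\mathbb D_i^C$, of dimensions $k$ and $c$. Their boundaries are the axes $L_i\subset Y_i$.

Let $\Theta$ be the graph with two fixed vertices $v_1,v_2$ joined by $p$ freely permuted edges. The decomposition $W=U\cup\mathbb D_2$ gives a $C$-map $\theta\colon W\to\Theta$ with $\theta(F_i)=v_i$, which sends bicollars of the gluing regions onto the edges. By van Kampen's theorem, $\theta$ is an isomorphism on $\pi_1$. Its restriction to $N$ is surjective on $\pi_1$. If $n\ge6$, the $Y_i$ are simply connected and this restriction is an isomorphism on $\pi_1$.

Let $\widetilde N\subset\widetilde W$ be the covers pulled back from the tree $\widetilde\Theta$. Fix adjacent vertices $\tilde v_1,\tilde v_2$ of the tree over $v_1,v_2$. Their stabilisers $P_1,P_2$ in the group of lifts of the $C$-action are two different lifts of $C$. We also write $F_i$ and $L_i$ for the lifts over $\tilde v_i$. They are fixed by $P_i$.

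**Lemma 4.1.** *In $\widetilde N$, the sphere $L_2$ bounds a finite chain $\sigma$ with $\sigma\cdot L_1=\pm\ell(K_1)\ell(K_2)\ne0$.*

*Proof.* Let $\lambda_g=S^{c-1}\times\mathrm{pt}$ in the gluing hypersurface of $N$ labelled by $g\in C$. In $Y_2$ this is a meridian of $gK_2$. Hence $L_2$ is homologous in $Y_2$ to $\sum_g\pm\ell(K_2)\lambda_g$.

In $Y_1$, the sphere $\lambda_g$ is the framed push-off of $gK_1$. It bounds a chain $\sigma_g$ in $Y_1$. Indeed, $H_{c-1}(Y_1)=0$ if $c<k$, while for $c=k$ all linking numbers of $\lambda_g$ with the translates of $K_1$ vanish. Computing in $\partial\mathbb D_1$ gives $\sigma_g\cdot L_1=\pm\ell(K_1)$.

In $\widetilde N$, the copy of $Y_2$ over $\tilde v_2$ is adjacent to $p$ different copies of $Y_1$. Exactly one of them lies over $\tilde v_1$. Capping off the $\lambda_g$ in these copies gives $\sigma$. ∎

**Lemma 4.2.** *Forgetting the action, $N$ bounds a compact topological manifold $V$ such that $\theta|_N$ extends to a homotopy equivalence $V\to\Theta$. If $n\ge6$, then $N$ is the smooth boundary of a 1-handlebody $V$ with this property.*

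*Proof for $n\ge6$.* First, any two spanning discs of a parametrised sphere $gK_1$ induce the same framing, up to homotopy and a constant change of basis. To see this, push them into opposite hemispheres of $S^n$. They form an embedded $S^c$ whose normal bundle is clutched by the difference of the framings. This bundle is trivial. For $c=3$, this holds because $\pi_2SO(k)=0$. For $c\ge4$, we have $2n>3(c+1)$, so the sphere is unknotted [H1].

Since $K_1$ is unlinked, it follows that its translates are standard framed spheres in disjoint balls $\beta_g\subset\partial\mathbb D_1$. Thus $Y_1\cap\beta_g$ is $D^c\times S^{k-1}$ minus an open ball, with the standard identification on $S^{c-1}\times S^{k-1}$.

Gluing these pieces to $Y_2$ gives $\partial\mathbb D_2$ minus $p$ balls. The rest of $Y_1$ is $\partial\mathbb D_1$ minus $p$ balls. So $N$ is the boundary of two $n$-balls joined by $p$ one-handles. Call this manifold $V$. Since $\pi_1V\cong\pi_1N\cong\pi_1\Theta$, the required extension exists.

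*Proof for $n=4$.* We use the following theorem of Freedman and Quinn, which holds for every fundamental group [FQ, Theorem 6.1]; see also [CKP, Theorem 4.2].

> Let $a_i,b_i$ be finitely many framed immersed 2-spheres in a compact 4-manifold $W$, with one distinguished transverse point of $a_i\cap b_i$ for each $i$. Suppose that all other intersections and self-intersections are paired by Whitney discs, and that every loop in the union of the spheres is null-homotopic in $W$. Then $W$ is topologically $s$-cobordant rel boundary to a manifold $W'$ containing disjoint punctured copies of $S^2\times S^2$ whose core spheres are homotopic, in the cobordism, to the $a_i,b_i$.

Lemma 3.2 provides disjoint immersed discs in $\mathbb D_1$ and in $\mathbb D_2$. Add local kinks so that each disc has signed self-intersection number zero. Let $a_g$ be the core of the handle labelled $g$, capped off by its disc in $\mathbb D_1$. Let $b_g$ be the cocore, capped off by its disc in $\mathbb D_2$. These spheres are framed, because we used zero framings.

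The sets $a_g\cup b_g$ are pairwise disjoint, and $a_g\cap b_g$ is one point. Each sphere lies in the simply connected union of a ball and one 2-handle. Hence its double points can be paired by Whitney discs, and every loop in the wedge $a_g\cup b_g$ is null-homotopic. So the theorem applies.

The Mayer–Vietoris sequence over the tree $\widetilde\Theta$ gives

$$0\to\bigoplus H_2(U)\to H_2(\widetilde W)\to\bigoplus H_1(D^2\times S^1)\to0,$$

and shows that all other reduced homology of $\widetilde W$ vanishes. The lifts of the $a_g$ form a basis on the left, and the lifts of the $b_g$ map to a basis on the right. Together they form a basis of $H_2(\widetilde W)$.

Replace the punctured copies of $S^2\times S^2$ in $W'$ by balls. The resulting manifold $V$ has boundary $N$, fundamental group $\pi_1W$, and acyclic universal cover. It is therefore aspherical, and $\theta|_N$ extends as required. ∎

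## 5. Proof of Theorem A

Write $d=n+j$. If $d=4$ or $(*)$ holds, take $n=d$. Otherwise take $n=4$. Let $T$ be the $j$-torus with trivial $G$-action, so that $T$ is a point when $j=0$.

For every subgroup $C\subset G$ of prime order, §4 gives $W_C,N_C,V_C,\Theta_C$ with $\dim W_C=n$. Start with $\coprod_C G\times_CW_C$, and take equivariant connected sums at free orbits of interior points until the result $X$ is connected. If $G$ has prime order, simply take $X=W_G$.

These sums change neither the boundary nor the fixed discs. Each $\pi_1W_C$ is a free factor of $\pi_1X$. Hence the boundary components of the universal cover $\widetilde X$ are copies of the $\widetilde N_C$.

### Relative strict hyperbolisation

Choose an invariant smooth triangulation of $X\times T$ in which all $F_i\times T$ and $F_i\times\mathrm{pt}$ are subcomplexes. Cone off each boundary component and barycentrically subdivide. The resulting complex $\widehat X$ has a canonical $G$-invariant simplicial map to the simplex $\Delta^d$. Its Charney–Davis strict hyperbolisation is the fibre product

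$$\mathcal H=\mathcal S\times_{\Delta^d}\widehat X,$$

where $\mathcal S\to\Delta^d$ is a strictly hyperbolised simplex. The group $G$ acts through the second factor. We use the following standard properties; see [DJ, §1], [CD, §7], [DJW, §2] and [Be1, §§2, 4].

- **(H1)** $\mathcal H$ is a compact, piecewise hyperbolic, locally CAT($-1$) complex, and $G$ acts by isometries.
- **(H2)** Each cone point has a single preimage, with the same link up to subdivision. Removing small open balls about these points leaves a compact PL $G$-manifold $R$ with $\partial R=\partial X\times T$. The projection gives a $G$-map $h\colon R\to X\times T$ that is the identity on the boundary.
- **(H3)** $\mathcal S$ is a compact connected oriented manifold with corners, and each of its faces maps with degree one to the corresponding face of $\Delta^d$. Consequently, hyperbolisation takes connected orientable $d$-manifolds to connected orientable $d$-manifolds. Also, replacing oriented simplices by their hyperbolisations is a chain map.

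Form a closed manifold $M$ by filling each boundary component of $R$ with the corresponding $V_C\times T$. Form a finite $G$-CW complex by using mapping cylinders instead, after making $\theta$ cellular:

$$B=R\ \cup\ \coprod_C G\times_C\big(\operatorname{Cyl}(N_C\to\Theta_C)\times T\big).$$

By Lemma 4.2, there is a homotopy equivalence $M\to B$ that is the identity on $R$ and a product with $\mathrm{id}_T$ on each filling. Define $\pi,\varphi,\Gamma,E$ as in Proposition 2.2.

By van Kampen's theorem, $h_*\colon\pi_1R\to\pi_1X\times\pi_1T$ factors through $\pi$. In particular, each $\pi_1(\Theta_C\times T)$ injects into $\pi$.

**Lemma 5.1.** *The complex $E$ is a model for $\underline E\Gamma$, so $M$ is aspherical. The group $\pi$ is centreless, and it is word-hyperbolic if $j=0$.*

*Proof.* By the injectivity just noted, the cylinders lift to copies of $\operatorname{Cyl}(\widetilde N_C\to\widetilde\Theta_C)\times\mathbb R^j$ in $E$. Collapse each of the contractible subcomplexes $\widetilde\Theta_C\times\mathbb R^j$ to a point. This gives an equivariant map $E\to\widehat E$ that is an ordinary homotopy equivalence. In particular, $\widehat E$ is simply connected.

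The space $\widehat E$ is a cover of $\mathcal H$ branched at the cone points. As in [DJW], give it the induced piecewise hyperbolic metric; this does not change the homotopy types of subcomplexes. There are finitely many shapes of cells, so the metric is complete. The links of its cone points are covering spaces of CAT(1) links, and so are CAT(1). Hence $\widehat E$ is CAT($-1$) [BH, II.5].

Let $H\subset\Gamma$ be finite. Then $\widehat E^H$ is nonempty and convex, hence contractible. The map $E^H\to\widehat E^H$ collapses subcomplexes of the form $\widetilde\Theta_C^H\times\mathbb R^j$. These are contractible, because a finite group acting on a tree has contractible fixed set. So $E^H$ is contractible, which proves the first assertion.

The group $\pi$ acts freely on $\widehat E$ away from the cone points. Fixed sets are convex, so a nontrivial element of $\pi$ fixes at most one point. Each cone point has nontrivial stabiliser $\pi_1(\Theta_C\times T)$, and is thus the unique fixed point of that stabiliser. A central element therefore fixes every cone point. There are at least two cone points, since otherwise $\pi$ would have cohomological dimension $j+1<d$. So the centre is trivial.

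Now let $j=0$. Subdivide $\mathcal H$ into hyperbolic simplices and consider the 1-skeleton of $\widehat E$. This graph is quasi-isometric to $\widehat E$ [BH, I.7.45], hence hyperbolic. The group $\pi$ acts on it with finitely many orbits of edges and trivial edge stabilisers. We claim that the graph is *fine*: each edge lies in only finitely many embedded circuits of any given length $m$.

Suppose such a circuit passes through a cone point along edges $e,e'$. Take a small closed ball about that point, and apply nearest-point projection onto the ball to the part of the circuit outside it. This gives a path from $e$ to $e'$ in the boundary of the ball, of length bounded in terms of $m$. That boundary is a rescaled copy of the link, which covers a finite complex. So, given $e$ and $m$, there are only finitely many choices for $e'$. All other vertices have finite valence, and the claim follows.

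By Bowditch's definition [Bo], $\pi$ is hyperbolic relative to the stabilisers of the cone points. These are finitely generated free groups. A group that is hyperbolic relative to hyperbolic subgroups is hyperbolic [Os, Corollary 2.41]. ∎

### The intersection number

Let $\overline R$ be the pullback of $\widetilde X\times T\to X\times T$ along $h$. It is the relative hyperbolisation of $\widetilde X\times T$, so it is connected and orientable by (H3).

This cover extends to regular covers $\overline M$ and $\overline B$ by attaching copies of $\widetilde V_C\times T$ and $\operatorname{Cyl}(\widetilde N_C\to\widetilde\Theta_C)\times T$, respectively. The manifold $\overline M$ is orientable, since each attached piece is orientable and has connected boundary. The group of lifts of $G$ to $\widetilde X$ acts on $\overline R$ and on $\overline B$.

Fix $C\subset G$ of prime order and a lift of the punctured $W_C$ to $\widetilde X$. We use the notation of §4 for this lift. The subgroups $P_1,P_2$ give two different lifts of $C$ to $\overline B$.

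Hyperbolising $F_1\times T$ and $F_2\times\mathrm{pt}$ gives finite chains $r_i$ in $\overline R^{P_i}$ with

$$\partial r_1=L_1\times T,\qquad \partial r_2=L_2\times\mathrm{pt}.$$

Their supports are disjoint. Since $\theta$ is constant on $L_i$, the lifted mapping cylinder contains the cone $cL_i$ on $L_i$, and this cone is fixed by $P_i$. We obtain cycles

$$z_1=r_1-cL_1\times T\ \text{ in }\overline B^{P_1},\qquad z_2=r_2-cL_2\times\mathrm{pt}\ \text{ in }\overline B^{P_2}.$$

Their dimensions $k+j$ and $c$ add up to $d$.

Both $\widetilde V$ and the lifted cylinder are contractible. So the corresponding classes in $\overline M$ are obtained by replacing $cL_i$ with any chain $\delta_i$ in $\widetilde V$ bounded by $L_i$. Choose a collar $\widetilde N\times[0,2]$ in $\widetilde V$, and make the following choices:

- $\delta_1$ is $L_1\times[0,2]$, capped off beyond the collar;
- $\delta_2$ is $L_2\times[0,1]$, capped off by the chain $\sigma\times\{1\}$ from Lemma 4.1.

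The two resulting cycles meet only at level 1 of the collar, where $\sigma$ meets $L_1$. Their intersection number is

$$\pm\,\sigma\cdot L_1=\pm\,\ell(K_1)\ell(K_2)\ne0.$$

By Lemma 5.1 and Proposition 2.2, $\varphi|_C$ is not realisable. Every nontrivial subgroup of $G$ contains such a $C$, so no nontrivial subgroup is realisable. Finally, $\varphi$ is injective, since its restriction to its kernel is realised by the trivial action. This proves Theorem A. ∎

## 6. Negative curvature and the corollaries

We use Ontaneda's Riemannian hyperbolisation in its relative form. It is established in [O1, §11], before the cusps are attached, using the smooth structures of [O2]. See also the account in [Be2, §18]. Theorem A and Corollary C do not depend on it.

> **Theorem (Ontaneda).** Let $X$ be a compact, smoothly triangulated manifold whose boundary components have fundamental groups with trivial Whitehead group. Let $g_0$ be a Riemannian metric on $\partial X$, and let $\eta>0$ and $t_0\in\mathbb R$. For a sufficiently large hyperbolising piece, the relative strict hyperbolisation $R$ of $X$ has a smooth structure and a Riemannian metric with the following properties. All sectional curvatures are within $\eta$ of $-1$. For some $t_1\ge t_0$, a collar of $\partial R$ is isometric to
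> $$\big(\partial X\times[t_1,t_1+1],\ dt^2+e^{2t}g_0\big),$$
> with $\partial R$ at $t=t_1$.

**Proof of Theorem B.** Under $(*)$ we have $j=0$, and each $V=V_C$ is a smooth 1-handlebody. Such a handlebody is the conformal compactification of a quotient of $\mathbb H^d$ by a classical Schottky group, where orientation-reversing generators are allowed. Near $N=\partial V$, the hyperbolic metric has the standard normal form

$$dt^2+e^{2t}\gamma_t,\qquad \gamma_t=g_0+O(e^{-t})\quad(t\to\infty).$$

Here $g_0$ is a metric on $N$, and the estimate holds with all derivatives.

Fix a smooth function $\chi\colon\mathbb R\to[0,1]$ equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. Replace $\gamma_t$ by $g_0+\chi(t-s)(\gamma_t-g_0)$. The level sets then have intrinsic curvature $O(e^{-2t})$. Their shape operators are $\mathrm{Id}+O(e^{-t})$, with derivatives $O(e^{-t})$. These estimates are uniform in $s$.

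By the Gauss, Codazzi and Riccati equations, the sectional curvatures for $t\ge s$ are $-1+O(e^{-s})$. For large $s$, we therefore get a metric on the interior of $V$ that has curvatures within $\eta$ of $-1$ and equals $dt^2+e^{2t}g_0$ for $t\ge s+1$.

The components of $\partial X$ have free fundamental groups, whose Whitehead groups vanish [St]. Apply Ontaneda's theorem with these metrics $g_0$ and with $t_0>s+1$. Truncate each handlebody at $t=t_1$ and glue it to $R$. The metrics match, and we obtain a closed Riemannian manifold with curvatures within $\eta$ of $-1$.

The proof of Theorem A applies to this manifold. That proof allows any hyperbolising piece, and it does not require $G$ to preserve the new metric or smooth structure. It also allows any gluing homeomorphism $\partial V\cong N$, because $\pi_1\partial V\to\pi_1V$ is an isomorphism. Taking $\eta$ small and rescaling gives curvatures in $[-1-\varepsilon,-1]$. ∎

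**Proof of Corollary C.** Take $G=C_p$, $X=W$ and $c=k=d/2$. The action preserves the orientations of $\mathbb D_1$ and $\mathbb D_2$, so $W$ is orientable. Hence so are $R$, $V$ and $M$.

The fixed set $B^{C_p}=R^{C_p}\cup cL_1\cup cL_2$ is the hyperbolisation of $\widehat X^{C_p}=S^{d/2}\sqcup S^{d/2}$. It is therefore a closed PL manifold of dimension $d/2$. Since $B=\pi\backslash\underline E\Gamma$ by Lemma 5.1, we have $B^{C_p}\simeq M^{hC_p}$; see [K2] and [K1, §2]. ∎

**Proof of Corollary D.** Take the group $\Gamma$ from the proof of Theorem B with $G=C_p$. It contains the fundamental group $\pi$ of a closed negatively curved $d$-manifold with index $p$. So it is hyperbolic with boundary $S^{d-1}$.

Suppose that $\Gamma$ acted properly and cocompactly on a contractible manifold $Z$ without boundary. The torsion-free group $\pi$ would act freely, and the action of $\Gamma/\pi$ on the closed aspherical manifold $\pi\backslash Z$ would realise $\varphi$. This is a contradiction. ∎
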